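# The Lyapunov and Birkhoff spectra of smooth surface diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $C^\infty$ diffeomorphism of a closed surface, we determine the topological entropy of the level sets of Birkhoff averages and of nonnegative Lyapunov exponents. We also determine the Hausdorff dimension of every such Lyapunov level set that has positive entropy. No hyperbolicity, transitivity or restriction on tangencies is assumed.

## 1. Introduction

Let $f$ be a $C^\infty$ diffeomorphism of a closed surface $M$, and let $\Phi$ be a continuous map from $M$ to a real Hilbert space. Write $S_n$ for Birkhoff sums, and $\chi(x)=\lim\frac1n\log\|Df^n(x)\|$ when the limit exists. The basic problem of multifractal analysis is to compute the size of the sets
$$\mathcal K(\alpha)=\{x:\tfrac1nS_n\Phi(x)\to\alpha\},\qquad \mathcal L(\chi)=\{x:\chi(x)=\chi\}$$
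in terms of invariant measures.

### Previous results

The problem is solved for uniformly hyperbolic conformal systems (Weiss [22], Barreira–Saussol [2]). The entropy of $\mathcal K(\alpha)$ is known under specification-type hypotheses (Takens–Verbitskiy [20], Pfister–Sullivan [18]) or differentiability of the pressure (Climenhaga [6]). In dimension one there are general theorems allowing critical points (Gelfert–Przytycki–Rams [10], and recently Arima [1]).

For non-uniformly hyperbolic diffeomorphisms, Liang, Sun and Tian [15] constructed generic points for every invariant measure carried by a Pesin set of a fixed ergodic hyperbolic measure. Liang, Liao, Sun and Tian [14] computed the entropy of these sets of generic points.

Full spectra on surfaces were known for particular systems, such as the Katok map (Wang [21]). In the presence of tangencies, the best results I know are Takahasi's [19]. They concern strongly dissipative Hénon-like maps at the first bifurcation, where there is a single orbit of tangency.

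Buzzi, Crovisier and Sarig [4, 5] developed a general theory of the ergodic measures of smooth surface diffeomorphisms. It does not bound level sets from above by ergodic measures, because a point of a level set need not be typical for any ergodic measure. To my knowledge, the problem for general surface diffeomorphisms has remained open.

### New results

For an ergodic measure $\nu$, let $h(\nu)$ be its entropy and $\chi^-(\nu)\le\chi^+(\nu)$ its exponents. Put
$$E(\alpha)=\lim_{\varepsilon\to0}\sup\Big\{h(\nu):\nu\text{ ergodic},\ \Big|\int\Phi\,d\nu-\alpha\Big|<\varepsilon\Big\}.$$
Define $E(\alpha,\chi)$ in the same way, with the extra condition $|\chi^+(\nu)-\chi|<\varepsilon$. We use Bowen's entropy $h_{\rm top}$ for noncompact sets, with $\sup\emptyset=h_{\rm top}(\emptyset)=0$.

**Theorem A.** *For every $f$, $\Phi$ and $\alpha$ as above:*

(a) $h_{\rm top}(\mathcal K(\alpha))=E(\alpha)$.

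(b) $h_{\rm top}(\mathcal K(\alpha)\cap\mathcal L(\chi))=E(\alpha,\chi)$ *for every $\chi\ge0$.*

(c) *For every $\chi>0$,*
$$\dim_H(\mathcal K(\alpha)\cap\mathcal L(\chi))\le1+\frac{E(\alpha,\chi)}{\chi},$$
*with equality whenever $E(\alpha,\chi)>0$.*

Taking $\Phi=0$ gives the Lyapunov spectrum. The theorem applies, for instance, to the standard map at every parameter. The word "ergodic" cannot be dropped from the definition of $E$, as an Axiom A diffeomorphism with two horseshoes shows.

**Corollary B.** *For every invariant measure $\mu$, the set of $\mu$-generic points has entropy*
$$\inf_U\sup\{h(\nu):\nu\in U\text{ ergodic}\},$$
*where $U$ ranges over the weak-\* neighbourhoods of $\mu$.*

**Corollary C.** *If $h_{\rm top}(f)>0$, then*
$$\dim_H\{x:\chi(x)\text{ exists and is positive}\}=1+\sup\Big\{\frac{h(\nu)}{\chi^+(\nu)}:\nu\text{ ergodic},\ h(\nu)>0\Big\}.$$

**Corollary D.** *Let $f$ be topologically transitive with positive entropy, and put $P(t)=\sup\{h(\nu)-t\chi^+(\nu):\nu\text{ ergodic},\ h(\nu)>0\}$. Then, for $\chi\ge0$,*
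$$h_{\rm top}(\mathcal L(\chi))=\max\Big\{0,\ \inf_{t\in\mathbb R}\,(P(t)+t\chi)\Big\}.$$

### Method

We start from the idea of [15]: realize an infinite list of orbit segments by a single orbit, allowing the constants to degenerate along the list, and repeat each stage long enough to absorb the cost of the next.

In [15] the segments begin and end in Pesin blocks. Ours come from an arbitrary level set. The main new point is that positive entropy alone makes enough of them concatenable. We extract a family of segments whose beginning, middle and end are almost independent (§4). Independence forces crossings of stable and unstable curves (§5). Most of these crossings are quantitatively transverse (§§6–7).

The use of quadrilaterals, and of a Sard-type argument for laminations, is inspired by [4].

## 2. Conventions and quoted results

Manifolds are isometrically embedded in Euclidean spaces. We put $\|\sigma\|_r=\max_{1\le s\le r}\sup\|D^s\sigma\|$. The closed Bowen ball is $B_n(y,\varepsilon)$. Two points are $(n,\varepsilon)$-separated if they are more than $\varepsilon$ apart at some time in $[0,n)$.

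The entropy $h_{\rm top}(Z)$ is monotone and countably stable. It is at most the growth rate of separated subsets of $Z$, and it is at least $h(\nu)$ if $\nu(Z)=1$ [3, 17]. Ruelle's inequality gives $\chi^-(\nu)\le-h(\nu)$ and $h(\nu)\le\chi^+(\nu)$ when $\nu$ is ergodic and $h(\nu)>0$.

**(Y) Yomdin's theorem** [24, 11]. *Let $F$ be a $C^\infty$ diffeomorphism of a closed manifold, $k\ge1$ and $\delta>0$. For every large $r$ there are $\varepsilon,C>0$ with the following property. Let $\sigma$ map $[0,1]^k$ into the manifold, with $\|\sigma\|_r\le1$. Then each set $\sigma^{-1}B_n(y,\varepsilon)$ is covered by the images of at most $Ce^{\delta n}$ $C^r$ maps $\phi:[0,1]^k\to[0,1]^k$ satisfying $\|F^j\sigma\phi\|_r\le1$ for $0\le j\le n$.*

**(S) Quantitative Sard theorem** [23]. *If $\sigma:[0,1]^2\to\mathbb R^D$ has $\|\sigma\|_r\le1$, and $0<\eta<1$, then the image of the set where the smaller singular value of $D\sigma$ is at most $\eta$ is covered by $C_{r,D}\,\eta^{-1-2/r}$ balls of radius $\eta$.*

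A *quadrilateral* is an open Jordan domain, with closure inside a chart diffeomorphic to $\mathbb R^2$, bounded by four arcs with transverse corners. The arcs must lie alternately in $W^u(p)\setminus\{p\}$ and $W^s(p)\setminus\{p\}$, for one saddle periodic point $p$. The family $\mathcal Q$ of quadrilaterals is countable and $f$-invariant. By Poincaré recurrence, their boundaries are null for all invariant measures.

**(Q)** ([4, Proposition 2.19]; see also [7, §2].) *If $\nu$ is ergodic and $h(\nu)>0$, then $\nu$-almost every point lies in quadrilaterals of arbitrarily small diameter.*

The references allow the four sides to belong to different points of a periodic orbit. On such an orbit the relation $W^u(p)\pitchfork W^s(p')\ne\emptyset$ is transitive and $f$-invariant, hence symmetric. The inclination lemma therefore replaces the sides by nearby arcs of the form we require.

Let $\pi:\hat M\to M$ be the projective tangent bundle, with a metric for which $\pi$ is 1-Lipschitz. Let $\hat f$ be the induced diffeomorphism. Put
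$$\psi(x,[v])=\log\frac{|Df(x)v|}{|v|},\qquad\omega(x)=\log|\det Df(x)|.$$
Functions on $M$ are also regarded as functions on $\hat M$.

**Lemma 1.** *If $|S_j\psi(\hat x)-j\chi|\le\beta$ and $|S_j\omega(\hat x)-jd|\le\beta$ for $0\le j\le n$, then*
$$\big|\log\|Df^n(\pi\hat x)\|-n\max(\chi,d-\chi)\big|\le4\beta+\log n+C,$$
*where $C$ depends only on $f,\chi,d$.*

*Proof.* In orthonormal frames adapted to the lines $\hat f^j\hat x$, the derivatives are upper triangular. The diagonal entries of their product have moduli $e^{n\chi\pm\beta}$ and $e^{n(d-\chi)\pm2\beta}$. The off-diagonal entry is a sum of $n$ terms, the $j$-th of modulus at most $Ce^{(n-j)\chi+j(d-\chi)+4\beta}$. ∎

Fix a dense sequence $(\varphi_i)$ in the unit ball of $C(M)$, and put $\Phi_0=(2^{-i}\varphi_i)_i:M\to\ell^2$. We metrize the weak-\* topology by $\operatorname{dist}(\mu,\nu)=|\int\Phi_0\,d\mu-\int\Phi_0\,d\nu|$. We write $e_n(x)=\frac1n\sum_{j<n}\delta_{f^jx}$.

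## 3. The concatenation property and its consequences

Let $\Psi$ be a continuous map from $\hat M$ to a Hilbert space, and let $a$ be a vector in that space. Put
$$Z_\eta=\pi\{\hat x:\limsup|\tfrac1nS_n\Psi(\hat x)-a|<\eta\},\qquad h_*=\inf_{\eta>0}h_{\rm top}(Z_\eta).$$

**Proposition 2.** *Suppose $0<h<h_*$. There exist an $\hat f$-invariant measure $\hat\mu$ with $\int\Psi\,d\hat\mu=a$, a number $\varepsilon_1>0$, and a class of smooth arcs, called admissible, with the following properties.*

*In a fixed chart, the admissible arcs are graphs of 1-Lipschitz functions $[-1,1]\to[-1,1]$, and they include all constant graphs. Put*
$$\mu=\pi_*\hat\mu,\qquad d=\int\omega\,d\mu,\qquad\lambda=\max\Big(\int\psi\,d\hat\mu,\ d-\int\psi\,d\hat\mu\Big).$$
*For every $\varepsilon>0$ there are integers $T\ge1$ and $N\ge e^{(h-\varepsilon)T}$ such that every admissible arc $\gamma$ contains $N$ subarcs for which:*

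1. *$f^T$ maps each subarc onto an admissible arc;*
2. *points of different subarcs are $(T,\varepsilon_1)$-separated;*
3. *every point $x$ of a subarc satisfies $\operatorname{dist}(e_T(x),\mu)\le\varepsilon$ and $|\frac1TS_T\psi(T_x\gamma)-\lambda|\le\varepsilon$.*

The proof occupies §§4–7. We first derive the results of §1.

**Lemma 3.** *If $\chi>0$ and $\liminf\frac1n\log\|Df^n(x)\|>\chi$ on $Z$, then $\dim_HZ\le1+h_{\rm top}(Z)/\chi$.*

*Proof.* By countable stability, we may assume $\|Df^n\|\ge e^{\chi n}$ on $Z$ for all $n\ge n_0$. Fix $s>h_{\rm top}(Z)$ and $\delta>0$, and take $r,\varepsilon$ from (Y). Cover $Z$ by balls $B_{n_i}(y_i,\varepsilon)$, with $\min n_i$ arbitrarily large and $\sum e^{-sn_i}\le1$.

A ball of order $n$ is covered by $Ce^{\delta n}$ squares $\sigma$ with $\|\sigma\|_r\le1$ and $\|f^n\sigma\|_r\le1$. Wherever $\sigma$ takes a value in $Z$, the smaller singular value of $D\sigma$ is therefore at most $e^{-\chi n}$. By (S), the part of $Z$ in this Bowen ball is covered by $Ce^{\delta n+(1+2/r)\chi n}$ balls of radius $e^{-\chi n}$.

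Hence $\dim_HZ\le1+2/r+(s+\delta)/\chi$. Let $r\to\infty$, $\delta\to0$ and $s\to h_{\rm top}(Z)$. ∎

### Proof of Theorem A

For (a), take $\Psi=\Phi$, $a=\alpha$, $Z=\mathcal K(\alpha)$ and $E=E(\alpha)$. For (b) and (c), take $\Psi=(\Phi,\psi)$, $a=(\alpha,\chi)$, $Z=\mathcal K(\alpha)\cap\mathcal L(\chi)$ and $E=E(\alpha,\chi)$. We prove
$$h_{\rm top}(Z)=E=h_*.\tag{1}$$

**Upper bounds by $h_*$.** At any point, the directions with $|Df^nv|<n^{-2}\|Df^n\||v|$ have measure $O(n^{-2})$. By Borel–Cantelli, if $\chi(x)$ exists then some direction at $x$ grows at exactly that rate. Thus $Z\subset Z_\eta$. Likewise, $Z_\eta$ has full measure for each ergodic measure in the supremum defining $E$, once $\varepsilon<\eta/2$. Hence $h_{\rm top}(Z)\le h_*$ and $E\le h_*$.

If $h_*=0$, this proves (1). Otherwise fix $0<h<h_*$ and apply Proposition 2.

**Ergodic measures.** Fix $\varepsilon<h/2$, with its $T$ and $N$. Let $Y$ be the compact set of those $\hat x$ for which every $\hat f^{iT}\hat x$, $i\ge0$, satisfies the two estimates in item 3. The set $Y'=\bigcup_{0\le j<T}\hat f^jY$ is compact and forward invariant.

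Iterating the proposition shows that $\pi Y'$ contains $(iT,\varepsilon_1)$-separated sets of size $N^i$. By the variational principle, it carries an ergodic measure $\nu_\varepsilon$ with $h(\nu_\varepsilon)\ge h-2\varepsilon$.

A typical point of $\nu_\varepsilon$ has a lift in $Y'$. So $\operatorname{dist}(\nu_\varepsilon,\mu)\le\varepsilon$, and one exponent of $\nu_\varepsilon$ is within $\varepsilon$ of $\lambda$. The sum of the exponents is $\int\omega\,d\nu_\varepsilon$, which tends to $d$ as $\varepsilon\to0$. Since $\lambda\ge d-\lambda$, we get
$$\chi^+(\nu_\varepsilon)\to\lambda,\qquad\chi^-(\nu_\varepsilon)\to d-\lambda.$$
Ruelle's inequality gives $\lambda\ge h$ and $d-\lambda\le-h$. In cases (b) and (c), the number $\chi=\int\psi\,d\hat\mu$ is nonnegative and equals $\lambda$ or $d-\lambda$, so $\chi=\lambda$. In all cases $E\ge h$.

**Infinite concatenation.** Take $\varepsilon^{(i)}\to0$, with corresponding $T_i$ and $N_i$. As in [15], choose integers $R_i\ge1$ so large that $T_{i+1}/\sum_{j\le i}R_jT_j\to0$. Starting from any admissible arc $\gamma$, apply the proposition $R_1$ times with $\varepsilon^{(1)}$, then $R_2$ times with $\varepsilon^{(2)}$, and so on.

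This gives nested families of disjoint subarcs of $\gamma$, with limit set $Z_\gamma$. If $t_k$ is the time elapsed after $k$ steps, then $t_{k+1}/t_k\to1$. So every $x\in Z_\gamma$ satisfies $e_n(x)\to\mu$ and $\frac1nS_n\psi(T_x\gamma)\to\lambda$. Lemma 1 gives $\chi(x)=\lambda$. Hence $Z_\gamma\subset Z$.

Distribute mass equally at each step. An arc of level $k$ has mass at most $e^{-(h-o(1))t_k}$ and length $e^{-(\lambda+o(1))t_k}$, uniformly. For $t_k\le n<t_{k+1}$, a ball $B_n(y,\varepsilon_1/2)$ meets at most one arc of level $k$. A subarc of $\gamma$ of length at most $e^{-\lambda t_k}$ meets at most $e^{o(t_k)}$ of them. The mass distribution principle gives
$$h_{\rm top}(Z_\gamma)\ge h,\qquad\dim_HZ_\gamma\ge h/\lambda.$$
Letting $h\to h_*$ proves (1), and so (a) and (b).

In case (c), the dimension bound holds on every horizontal segment of a square. Marstrand's slicing inequality [9, Chapter 7] gives $\dim_HZ\ge1+h/\chi$ for all $0<h<E$. The upper bound follows from Lemma 3, applied with thresholds increasing to $\chi$. ∎

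### Proofs of the corollaries

Corollary B is Theorem A(a) with $\Phi=\Phi_0$.

For Corollary C, take $\Phi=0$ and call the supremum $D$. The lower bound follows from Theorem A(c). For the upper bound, fix $\varepsilon>0$ and note that $E(0,\chi)\le D\chi$. By (1) and Lemma 3, each $\chi>0$ has a neighbourhood $I$ with $\dim_H\{x:\chi(x)\in I\}\le1+D+\varepsilon$. Countably many such neighbourhoods cover $(0,\infty)$.

For Corollary D, let $S$ be the closure of
$$\{(\chi^+(\nu),s):\nu\text{ ergodic},\ h(\nu)>0,\ 0\le s\le h(\nu)\}.$$
By transitivity, all these measures are homoclinically related [4, Theorems 1 and 2]. Each is approximated in entropy and exponents by a horseshoe homoclinically related to it [13; 4, §2]. Any two such horseshoes lie in one transitive locally maximal hyperbolic set. On that set $\chi^+$ is the integral of a continuous function, and every invariant measure is approximated, weakly and in entropy, by ergodic ones [8]. Hence $S$ is convex.

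Now $E(0,\chi)$ is the height of $S$ above $\chi$, or $0$ if that slice is empty, and $P(t)=\max_{(\chi,s)\in S}(s-t\chi)$. Legendre duality finishes the proof. ∎

## 4. Homogeneous families of orbit segments

From now on $\Psi$, $a$ and $0<h<h_*$ are fixed. Call $\hat x$ *$(n,\eta)$-regular* if $|S_j\Psi(\hat x)-ja|\le\eta n$ for $0\le j\le n$. A *model* is a sequence $(\mathbb P_k,n_k)$ such that $n_k\to\infty$ and $\mathbb P_k$ is a finitely supported probability on $(n_k,\eta_k)$-regular points, for some $\eta_k\to0$.

Let $\mathcal U$ be a finite cover of $\hat M$ by arbitrary sets, and $J$ an interval of integers. A *$(\mathcal U,J)$-name* of $\hat x$ is a word $(U_j)_{j\in J}$ with $\hat f^j\hat x\in U_j\in\mathcal U$. Let $H_{\mathbb P}(\mathcal U,J)$ be the least Shannon entropy of a random variable that assigns to each point one of its names. This quantity is subadditive in $J$. For every event $G$,
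$$H_{\mathbb P}(\mathcal U,J)\le\log2+\mathbb P(G)H_{\mathbb P(\cdot|G)}(\mathcal U,J)+\mathbb P(G^c)H_{\mathbb P(\cdot|G^c)}(\mathcal U,J).\tag{2}$$

**A first model.** Choose $\delta>0$ with $h+2\delta<h_*$, and let $\varepsilon_0$ be the radius given by (Y) for $f$ and squares. Fix a finite open cover $\mathcal V$ of $M$ of mesh less than $\varepsilon_0$, and put $\mathcal U_0=\pi^{-1}\mathcal V$. Choose $\varepsilon_1$ so that every closed ball of radius $2\varepsilon_1$ lies in a member of $\mathcal V$.

For $\eta>0$, the set $Z_\eta$ is covered by the countably many sets
$$\pi\{\hat x:|S_j\Psi(\hat x)-ja|\le\eta j\text{ for all }j\ge n_0\}.$$
One of them has entropy greater than $h+2\delta$. So for some $\varepsilon'>0$ and arbitrarily large $n$, there are at least $e^{(h+2\delta)n}$ points that are $(n,\eta)$-regular and have $(n,\varepsilon')$-separated projections.

By (Y), a ball $B_n(y,\varepsilon_0)$ contains at most $C_{\varepsilon'}e^{\delta n}$ of these projections. We can therefore keep at least $e^{hn}$ points with $(n,\varepsilon_0)$-separated projections. Their uniform measures, as $\eta\to0$, form a model with
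$$H_{\mathbb P_k}(\mathcal U_0,[0,n_k))\ge hn_k.\tag{3}$$

For $Q\in\mathcal Q$ put $\mathcal U_Q=\pi^{-1}\{Q,M\setminus Q\}$. Fix a countable family $\mathfrak U$ of finite covers, closed under joins, that contains $\mathcal U_0$, every $\mathcal U_Q$, and covers of arbitrarily small mesh.

**Lemma 4.** *There are a model, numbers $\rho(\mathcal U)$ for $\mathcal U\in\mathfrak U$ with $\rho(\mathcal U_0)\ge h$, and an invariant measure $\hat\mu$ with $\int\Psi\,d\hat\mu=a$, such that the following hold. Let $\mathcal U\in\mathfrak U$, and let $J_k\subset[0,n_k)$ be intervals with $\liminf|J_k|/n_k>0$.*

(i) $H_{\mathbb P_k}(\mathcal U,J_k)/|J_k|\to\rho(\mathcal U)$.

(ii) *If $\rho'<\rho(\mathcal U)$ and $W_k$ is a set of at most $e^{\rho'|J_k|}$ words, then the probability of having a $(\mathcal U,J_k)$-name in $W_k$ tends to $0$.*

(iii) *For every $\varphi\in C(\hat M)$, $\ \frac1{n_k}\max_{j\le n_k}|S_j\varphi-j\int\varphi\,d\hat\mu|\to0$ in probability.*

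*Proof.* Consider the quantities $\frac1nH_{\mathbb P}(\mathcal U,[0,n))$ for $\mathcal U\in\mathfrak U$, and $\frac1n\int S_n\varphi\,d\mathbb P$ for $\varphi$ in a countable dense subset of $C(\hat M)$. List them in a sequence, beginning with the one for $\mathcal U_0$. If all of them converge along a model, call the limit vector its *profile*. Every model has a subsequence with a profile.

By a diagonal argument, the profiles form a compact subset of a countable product of compact intervals. Maximizing the coordinates one after another gives a lexicographically largest profile $\rho$. By (3), $\rho(\mathcal U_0)\ge h$. Induction on the coordinates shows:

$(*)$ If $\rho\le\sum t_i\rho^i$ coordinatewise, for a finite convex combination of profiles with all $t_i>0$, then every $\rho^i$ equals $\rho$.

Take a model with profile $\rho$. Pushing $\mathbb P_k$ forward to the initial time of $J_k$, and using the length $|J_k|$, gives another model. The same holds for the two complementary intervals, except that an interval of length $o(n_k)$ is discarded. By subadditivity and $(*)$, every subsequential profile of the model on $J_k$ is $\rho$. This proves (i).

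In the same way, (2) and $(*)$ show that conditioning on events of probability bounded below preserves the profile $\rho$. The conditioned model then also has profile $\rho$ on the intervals $J_k$.

If (ii) failed along a subsequence, conditioning on the event in (ii) would give entropy at most $\rho'|J_k|$. This is a contradiction.

The averages $\frac1{n_k}\sum_{j<n_k}\hat f^j_*\mathbb P_k$ converge to an invariant measure $\hat\mu$, and regularity gives $\int\Psi\,d\hat\mu=a$. Fix a listed $\varphi$ and $t\in(0,1]$. Suppose that, with probability bounded below along a subsequence, the average of $\varphi$ over $[0,tn_k)$ exceeded $\int\varphi\,d\hat\mu$ by a fixed amount. Conditioning on this event would change the profile on that interval, which is impossible. The same applies to deviations from below. Using a finite grid of values of $t$, and then density, gives (iii). ∎

Fix this model, and put $\mu=\pi_*\hat\mu$.

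**Lemma 5.** *We have $h(\mu)>0$, and $\rho(\mathcal U_Q)>0$ for some $Q\in\mathcal Q$.*

*Proof.* Let $\mathcal P$ be a finite partition of $M$ that refines $\mathcal V$ and has $\mu$-null boundary. Write $\mathcal P^l=\bigvee_{0\le j<l}f^{-j}\mathcal P$. Let $\mathcal R$ be the partition generated by finitely many quadrilaterals with $\rho(\mathcal U_Q)=0$; the trivial partition is allowed.

Write $n=n_k$, identify $\mathbb P_k$ with its projection, and put $\mu_k=\frac1n\sum_{j<n}f^j_*\mathbb P_k$. Then $H_{\mathbb P_k}(\mathcal R^n)=o(n)$. Cut $[0,n)$ into blocks of length $l$ and average over the $l$ possible offsets. Since conditional entropy is concave in the measure,
$$H_{\mathbb P_k}(\mathcal P^n)\le H_{\mathbb P_k}(\mathcal R^n)+H_{\mathbb P_k}(\mathcal P^n|\mathcal R^n)\le o(n)+\frac nlH_{\mu_k}(\mathcal P^l|\mathcal R).$$
All boundaries are $\mu$-null and $\mu_k\to\mu$. Therefore
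$$h\le\rho(\mathcal U_0)\le\tfrac1lH_\mu(\mathcal P^l|\mathcal R).\tag{4}$$
With $\mathcal R$ trivial, this gives $h(\mu)\ge h$.

Suppose that every $\rho(\mathcal U_Q)$ vanishes. By martingale convergence, (4) holds with $\mathcal R$ replaced by the $\sigma$-algebra $\mathcal G$ generated by $\mathcal Q$.

Let $\Omega\in\mathcal G$ be the invariant set of points that lie in arbitrarily small quadrilaterals. Quadrilaterals induce a base for the topology of $\Omega$, so every Borel subset of $\Omega$ belongs to $\mathcal G$. By (Q), the restriction of $\mu$ to $M\setminus\Omega$ has zero entropy. Hence $H_\mu(\mathcal P^l|\mathcal G)=o(l)$, contradicting (4). ∎

## 5. Independence forces crossings

Fix $Q$ with $\rho_Q:=\rho(\mathcal U_Q)>0$. Let $p$ be its saddle and $\mathcal O$ the orbit of $p$. Since $h(\mu)>0$,
$$c_0:=\int d(x,\mathcal O)\,d\mu(x)>0.$$

Choose $\beta>0$ so that Hamming balls of radius $2\beta m$ in $\{0,1\}^m$ have at most $e^{\rho_Qm/4}$ elements. Choose $\kappa>0$ so that the collar $\mathcal N=\{x:d(x,\partial Q)\le2\kappa\}$ has $\mu(\mathcal N)<\beta$. Let $Q^+$ and $Q^-$ be the sets of points of $Q$ and of $M\setminus Q$, respectively, at distance greater than $\kappa$ from $\partial Q$.

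A *fence* is a subset of $M$ containing the zero set of a continuous function that is positive on $Q^+$ and negative on $Q^-$.

**Lemma 6.** *Let $\varepsilon>0$ be small, let $n=n_k$ be large, and put $m=\lfloor\varepsilon n\rfloor$. There are times $t\in[0,m)$ and $t'\in[n-m,n)$, and a set $\mathcal S\subset\hat M$ with at least $n^{-2}e^{(h-\varepsilon)(n-2m)}$ points, such that:*

(a) *the projections of distinct points of $\mathcal S$ are more than $2\varepsilon_1$ apart at some time in $[m,n-m)$;*

(b) *$|S_j\varphi(\hat x)-j\int\varphi\,d\hat\mu|\le m$ for $\hat x\in\mathcal S$, $\ 0\le j\le n$, and $\varphi\in\{\psi,\omega,d(\cdot,\mathcal O),\Phi_0\}$;*

(c) *for every $\hat x\in\mathcal S$ and any two fences $\mathcal F,\mathcal F'$, there is $\hat z$ with*
$$f^t\pi\hat z\in\mathcal F,\qquad f^{t'}\pi\hat z\in\mathcal F',\qquad d(\hat f^j\hat z,\hat f^j\hat x)\le1/n\quad(m\le j\le n-m).$$

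*Proof.* Put $J^-=[0,m)$, $J^0=[m,n-m)$, $J^+=[n-m,n)$ and $\delta=\varepsilon\rho_Q/1000$. Apply (Y) to $\hat f$ and $\hat f^{-1}$, for three-dimensional cubes, with this $\delta$ and a common $r$. Choose $\mathcal U\in\mathfrak U$ that refines $\mathcal U_Q$ and has mesh smaller than the resulting radii.

Let $\xi^-,\xi^0,\xi^+$ be entropy-minimizing assignments of $\mathcal U$-names on the three intervals. Together they give a name on $[0,n)$. So Lemma 4(i) yields
$$H(\xi^-)+H(\xi^0)+H(\xi^+)-H(\xi^-,\xi^0,\xi^+)=o(n).\tag{5}$$

**Step 1: connected cells.** For $\sigma:[0,1]^3\to\hat M$ write $\sigma_j=\hat f^j\sigma$. Apply (Y) starting at time $m$, and cut each resulting cube into $O(n^3)$ parts. The points with a given value of $\xi^0$ are then covered by at most $e^{2\delta n}$ cubes $\sigma$ such that, for $m\le j\le n-m$, we have $\|\sigma_j\|_r\le1$ and the image of $\sigma_j$ has diameter at most $1/n$.

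Assign to each point $\hat x$ of the support one such cube and a parameter in $\sigma^{-1}(\hat x)$. Let $\Sigma$ be the random variable consisting of $\xi^0$ and the index of the cube.

Next fix the values of $\Sigma$ and $\xi^-$. Apply (Y) for $\hat f^{-1}$ to $\sigma_m$, and subdivide again. The corresponding parameters are covered by at most $e^{2\delta n}$ connected subsets of $[0,1]^3$, whose images under $\sigma_j$ have diameter at most $1/n$ for all $j\in J^-$. Assign to each point one of these *past cells* containing its parameter. Let $A$ consist of $\xi^-$ and the index of the cell. Define *future cells* and a variable $B$ in the same way, using $\sigma_{n-m}$ and $\xi^+$.

Each of the three indices is an integer in $[1,e^{2\delta n}]$. So (5) gives
$$H(A)+H(B)+H(\Sigma)-H(A,B,\Sigma)\le7\delta n.$$
The left side is the mean of the random variable
$$\iota=\log\frac{\mathbb P(A,B,\Sigma)}{\mathbb P(A)\mathbb P(B)\mathbb P(\Sigma)},$$
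where $\mathbb P(A)$ denotes the probability of the value taken by $A$, and so on. The negative part of $\iota$ has mean at most $\mathbb E e^{-\iota}\le1$. By Markov's inequality, $\iota\le80\delta n$ with probability at least $9/10$.

Call a point *good* if:

- $\iota\le80\delta n$, and the estimates in (b) hold;
- each of its $\mathcal U_Q$-names on $J^-$ and $J^+$ has probability at most $e^{-3\rho_Qm/4}$;
- its projection visits $\mathcal N$ at most $\beta m$ times during each of $J^-$ and $J^+$.

There are at most $e^{3\rho_Qm/4}$ names of larger probability. So Lemma 4(ii) and (iii) show that good points have probability at least $3/4$.

Call a value of $\Sigma$ *rich* if, given that value, good points have conditional probability at least $1/2$. The set $G$ of good points with a rich value of $\Sigma$ has probability at least $1/4$.

**Step 2: a four-cycle.** Fix a rich value $\varsigma$, with cube $\sigma$. Form a bipartite graph by joining a value $a_1$ of $A$ to a value $b_1$ of $B$ when some good point has $(A,B,\Sigma)=(a_1,b_1,\varsigma)$. Joined values have intersecting cells. By the bound on $\iota$, the edges have measure at least $\frac12e^{-80\delta n}$ for the product of the laws of $A$ and $B$.

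Choose $a_1,a_2$ with the law of $A$ and $b_1,b_2$ with the law of $B$, all independent. By two applications of Cauchy–Schwarz (the usual count of four-cycles), all four pairs $(a_i,b_j)$ are edges with probability at least $\frac1{16}e^{-320\delta n}$.

A value of $A$ determines a $\mathcal U_Q$-name on $J^-$. The probability that $a_1$ and $a_2$ both lie on edges and have names within Hamming distance $2\beta m$ is at most
$$e^{\rho_Qm/4}e^{-3\rho_Qm/4}=e^{-\rho_Qm/2}.$$
The same holds for $b_1,b_2$. For large $n$ we have $2e^{-\rho_Qm/2}<\frac1{16}e^{-320\delta n}$. So there is a four-cycle in which both pairs of names differ in more than $2\beta m$ places.

Take good points with $\Sigma=\varsigma$ realizing $a_1$ and $a_2$. At some time $t\in J^-$, both project outside $\mathcal N$, and exactly one projects into $Q$. As $1/n<\kappa$, we can label the two past cells $A_\pm$ so that $\pi\sigma_t(A_\pm)\subset Q^\pm$. Similarly, the two future cells $B_\pm$ satisfy $\pi\sigma_{t'}(B_\pm)\subset Q^\pm$ for some $t'\in J^+$.

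**Step 3: crossing.** Let $\phi,\phi'$ be functions defining two fences. On the cube, consider
$$\zeta=\phi\circ\pi\sigma_t+i\,\phi'\circ\pi\sigma_{t'}.$$
It maps the connected sets $A_+,B_+,A_-,B_-$ into the open right, upper, left and lower half-planes, respectively. Cyclically consecutive sets intersect.

Suppose $\zeta$ has no zero. Then it has a continuous argument on the cube. On each of the four sets, this argument stays at distance less than $\pi/2$ from one determination of the central angle of the half-plane. Because consecutive sets intersect, this determination increases by exactly $\pi/2$ from each set to the next. Going once around the cycle gives a contradiction.

So $\zeta$ has a zero. Its image under $\sigma$ satisfies (c) for every point with $\Sigma=\varsigma$.

**Step 4: counting.** Take a maximal subset of $G$ with property (a). By the choice of $\varepsilon_1$, each of its points supplies one $(\mathcal U_0,J^0)$-name, and every point of $G$ has one of these names. By Lemma 4(ii), the subset has at least $e^{(h-\varepsilon)(n-2m)}$ elements. Keep those for which the pair $(t,t')$ takes its most frequent value. ∎

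## 6. Curves near a horseshoe

Unless stated otherwise, constants in this section depend only on $f$, $Q$, $\kappa$ and the choices made here.

### 6.1. The horseshoe and the admissible arcs

The corners of $Q$ are transverse homoclinic points of $p$. We use the Smale–Birkhoff horseshoe [12, §6.5], written in cross coordinates as in [16].

There is a smooth chart around $p$ containing $R=[-1,1]^2$, whose horizontal and vertical axes are local unstable and stable manifolds of $p$. There is also an iterate $g=f^q$ fixing $p$, with two branches $(x,y)\mapsto(x_1,y_1)$ given by
$$x=X_i(x_1,y),\qquad y_1=Y_i(x_1,y),\qquad(x_1,y)\in R,\quad i=0,1.$$
The smooth functions $X_i,Y_i:R\to(-1,1)$ have the following properties:

- their first partial derivatives have modulus at most $1/10$;
- $\partial_{x_1}X_i$ and $\partial_yY_i$ do not vanish;
- $X_0(R)\cap X_1(R)=Y_0(R)\cap Y_1(R)=\emptyset$;
- $X_0(0,y)=Y_0(x_1,0)=0$.

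Branch $0$ stays near $p$. Branch $1$ makes one homoclinic excursion between two long passages near $p$.

Each branch sends vectors of slope at most $1$ to vectors of slope at most $1/9$, and multiplies their horizontal component by at least $9$ in modulus. For a 1-Lipschitz function $u:[-1,1]\to[-1,1]$, the graph transform is
$$\Gamma_iu(x_1)=Y_i(x_1,u(x)),\qquad\text{where }x=X_i(x_1,u(x)).$$
The map $x_1\mapsto x$ is $\frac19$-Lipschitz. Symmetric statements hold for $g^{-1}$ and the transforms $\Gamma_i^*$ of vertical graphs $x=v(y)$.

We need one class of arcs that works for every order of differentiability in Yomdin's argument. For this we use weights, in the manner of Denjoy–Carleman classes. Extend $f$, $f^{-1}$, the chart and its inverse to maps between Euclidean spaces with bounded derivatives of each order. Let $L\ge2$ exceed all their Lipschitz constants by at least $1$.

Given $1=K_1\le K_2\le\cdots$, say that a curve $c$ has *scale $\Delta$* if $|c^{(s)}|\le K_s\Delta^s$ for all $s\ge1$. We choose the $K_s$ so that the following hold for $\Delta\ge1$.

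**(W1)** If $c$ has scale $\Delta$ and $F$ is one of the four maps, then $|(F\circ c)^{(s)}|\le LK_s\Delta^s$ for all $s\ge1$. In particular, $F\circ c$ has scale $L\Delta$.

**(W2)** If a plane curve $(x,y)$ has scale $\Delta$ and $|x'|\ge1/2$, then it is the graph of a function $u$ with $|u^{(s)}|\le K_s(24\Delta^3)^{s-1}$ for all $s\ge2$.

**(W3)** If $|u'|\le1$ and $|u^{(s)}|\le K_s\Delta^{s-1}$ for all $s\ge2$, then $\Gamma_iu$ satisfies the same bounds with $\Delta/2$ in place of $\Delta$. This also holds for graphs over subintervals, and for $\Gamma_i^*$.

To see that such a choice is possible, isolate the derivative of highest order in each case.

- In (W1), it occurs in the term $DF\cdot c^{(s)}$. The other terms are products of lower derivatives of total order $s$.
- In (W2), $(x')^{2s-1}u^{(s)}$ equals $(x')^{s-2}(x'y^{(s)}-y'x^{(s)})$ plus products of lower derivatives of total order $2s-1$. For large $K_s$ this gives $|u^{(s)}|\le3K_s(2\Delta)^{2s-1}$, which suffices.
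- In (W3), the coefficient of $u^{(s)}$ has modulus at most $9^{-s-1}$. The other terms are bounded multiples of products $\prod u^{(s_i)}$, with $2\le s_i<s$ and $\sum(s_i-1)\le s-1$.

In each case the condition at order $s$ holds once $K_s$ exceeds a number determined by $K_1,\dots,K_{s-1}$. So the $K_s$ can be chosen inductively.

A function $u:[-1,1]\to[-1,1]$ is *admissible* if $|u^{(s)}|\le K_s$ for all $s\ge1$. The admissible arcs are the graphs $y=u(x)$ of these functions. The class of admissible functions is convex and is preserved by the graph transforms.

A curve $c:[0,1]\to M$ is *bounded* if it has scale $1$. A *piece* of a curve is its restriction to a subinterval, reparametrized affinely by $[0,1]$. A curve of scale $\Delta$ splits into $\lceil\Delta\rceil$ bounded pieces.

### 6.2. Reparametrization

The first half of the next proof is Yomdin's argument for curves; compare [5, Theorem 4.13].

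**Lemma 7.** *For every $\delta>0$ there are $\eta,C>0$ with the following property. If $c$ is bounded, then each set $c^{-1}B_n(y,\eta)$ is covered by the parameter intervals of at most $Ce^{\delta n}$ pieces $\tilde c$ such that $f^j\tilde c$ is bounded for $0\le j\le n$. The same holds for $f^{-1}$.*

*Proof.* Fix $r\ge2$ and $n_0$. If $\eta$ is small and $\|c\|_r\le\eta$, then $\|f^jc\|_r\le1$ for $0\le j\le n_0$, and $|(f^{n_0}c)^{(r)}|\le2L^{n_0}\eta$.

Cut $[0,1]$ into $\lceil(2L^{n_0})^{1/r}\rceil$ equal parts. On each piece the $r$-th derivative of $f^{n_0}c$ is at most $\eta$, so this curve is within $\eta$ of a polynomial $P$ of degree less than $r$. The parameters mapped within $\eta$ of $f^{n_0}y$ lie in $\{|P-f^{n_0}y|\le2\eta\}$, which is a union of at most $r$ intervals.

On each of these, after reparametrization, the curve stays within $3\eta$ of a point and has $r$-th derivative at most $\eta$. By the Landau–Kolmogorov inequality, its norm $\|\cdot\|_r$ is at most $C_r\eta$. Cutting into $\lceil C_r\rceil$ parts restores the bound $\eta$.

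Thus each block of $n_0$ iterates multiplies the number of pieces by at most $C_r'L^{n_0/r}$. Choose $r$ with $L^{1/r}\le e^{\delta/3}$, and then $n_0$ with $C_r'\le e^{\delta n_0/3}$. After an initial subdivision, we obtain at most $Ce^{2\delta n/3}$ pieces with $\|f^j\tilde c\|_r\le1$ for all $j\le n$.

Suppose $f^j\tilde c$ has scale $\Delta\ge1$. Then $f^{j+1}\tilde c$ has scale $L^{1/r}\Delta$: for orders $s\le r$ use the bound just proved, and for $s>r$ use (W1). So all iterates have scale $e^{\delta n/3}$, and one more subdivision finishes the proof. ∎

### 6.3. Two families of fences

Choose a multiple $q_0$ of $q$ such that the unstable sides of $Q$ lie in the interior of $f^{q_0}([-1,1]\times\{0\})$, and the stable sides lie in the interior of $f^{-q_0}(\{0\}\times[-1,1])$.

If $u$ and $v$ are $C^1$-small, then
$$\mathcal F(u,v)=f^{q_0}\{y=u(x)\}\ \cup\ f^{-q_0}\{x=v(y)\}$$
is a fence. Indeed, the transverse corners persist, so this set contains a loop uniformly close to $\partial Q$. Take the distance to this loop, with a plus sign at points of the chart of $Q$ around which the loop has nonzero winding number, and a minus sign elsewhere. This function is continuous and has the required signs on $Q^\pm$.

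The transforms $\Gamma_0$ and $\Gamma_0^*$ contract admissible functions uniformly to $0$ in $C^0$, hence also in $C^1$. Fix $l_0$ so that $l_0$ applications make every admissible function small enough for the preceding paragraph. For admissible $u$ and $w\in\{0,1\}^l$, put
$$u_w=\Gamma_0^{l_0}\Gamma_{w_l}\cdots\Gamma_{w_1}u,\qquad v_w=(\Gamma^*_0)^{l_0}\Gamma^*_{w_l}\cdots\Gamma^*_{w_1}0.$$

**Lemma 8.** *There are an integer $b\ge1$ and a constant $C$, independent of $u$ and $l\ge1$, such that for $w\ne w'$ we have, pointwise,*
$$|u_w-u_{w'}|\ge\theta:=2^{-bl},\qquad|u_w'-u_{w'}'|\le C|u_w-u_{w'}|.$$
*The same holds for the $v_w$.*

*Proof.* Just after the last position where the words differ, the two functions take values in the disjoint compact sets $Y_0(R)$ and $Y_1(R)$. Their difference $D$ then satisfies $|D|\ge c$ and $|D'|\le C|D|$. From then on the same transforms are applied to both.

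Join the two functions by a segment $u^\tau$, $0\le\tau\le1$, and differentiate $\Gamma_iu^\tau$ in $\tau$. The new difference is
$$\tilde D(x_1)=\int_0^1k_\tau(x_1)\,D(x_\tau(x_1))\,d\tau,\qquad k_\tau=\frac{\partial_yY_i}{1-\partial_yX_i\cdot(u^\tau)'(x_\tau)},$$
where $x_\tau(x_1)$ is the preimage coordinate for $u^\tau$.

The functions $k_\tau$ have a fixed sign, and satisfy $|k_\tau|\ge c$ and $|k_\tau'|\le C_0|k_\tau|$ uniformly. Also $|x_\tau'|\le1/9$. Hence $\min|\tilde D|\ge c\min|D|$ and $|\tilde D'|\le(C_0+C/9)|\tilde D|$. Taking $C\ge2C_0$ and $b$ large proves both claims by induction. ∎

### 6.4. Transversality and return

Let $c$ be a bounded curve, and let $(x(s),y(s))$ be its image under the extended coordinate map. Call $w$ *bad for $c$* if $c(s)$ lies on the graph of $u_w$ for some $s$ such that
$$s\notin[\theta,1-\theta]\qquad\text{or}\qquad|(y-u_w(x))'(s)|<\theta.$$
Define bad words for the family $v_w$ symmetrically. The next lemma is a quantitative relative of the dynamical Sard theorem [4, Theorem 4.2].

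**Lemma 9.** *For large $l$, uniformly in $u$ and $c$, at most $2^{l/2}$ words are bad for $c$, in either family.*

*Proof.* Put $r=4b$, and extend the $u_w$ to $\mathbb R$ with uniformly bounded $C^{r+1}$ norms. The functions $G_w=y-u_w(x)$ then have uniformly bounded derivatives up to order $r+1$.

Choose a parameter $s_w$ witnessing each bad word. By Lemma 8, $|G_w(s_{w'})|\ge\theta$ for $w'\ne w$, so these parameters are at least $\theta/C$ apart. In particular, only boundedly many lie outside $[\theta,1-\theta]$. Discard those.

Suppose there were more than $2^{l/2}$ bad words. Then some interval of length at most $2^{-l/4}$ contains at least $2^{l/4}/4$ remaining parameters. Divide it repeatedly into $\Lambda=(2r)^{8b}$ equal parts, until the parts are shorter than $\theta/C$. If every interval had at most $2r$ occupied parts, there would be only $O(2^{l/8})$ parameters.

So some interval $I$, with $|I|\le2^{-l/4}$, contains $r$ parameters $s_1,\dots,s_r$ that are mutually at least $|I|/\Lambda$ apart. Let $w_1,\dots,w_r$ be their words. Put $G=G_{w_1}$ and $V=\sup_I|G'|$. Since $G(s_1)=0$, we have $|G|\le|I|V$ on $I$.

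Now $G(s_i)=(u_{w_i}-u_{w_1})(x(s_i))$, so Lemma 8 gives
$$|G'(s_i)|\le|G'_{w_i}(s_i)|+C|G(s_i)|\le\theta+C|I|V.$$
Lagrange interpolation of $G'$ at these $r$ points yields $V\le C(\theta+|I|V+|I|^r)$. Since $|I|^r\le\theta$ and $|I|$ is small, $V\le C\theta$. But then
$$\theta\le|G(s_2)|\le C|I|\theta,$$
which is false for large $l$. ∎

**Lemma 10.** *There is a constant $C_2$ such that the following holds for large $l$. Suppose $c$ is bounded, $c(s_*)$ lies on the graph of $v_w$, and $w$ is not bad for $c$. Then for every integer $k\ge C_2l$ there is an interval $I\subset[s_*-\theta^2,s_*+\theta^2]$ such that $g^kc(I)$ is an admissible arc. On $I$, the speed $|c'|$ is within a factor $2$ of $|c'(s_*)|$.*

*Proof.* The forward $g$-orbit of $c(s_*)$ follows the two branches along admissible vertical graphs, and eventually lies on the vertical axis. Its positive iterates stay in a fixed compact subset of the interior of $R$.

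In coordinates, write $c'(s_*)=a_1(1,0)+a_2(v_w',1)$. Then $|a_1|\ge\theta$ and $|a_2|\le C$. Under $Dg^j$, the first summand has slope at most $1/9$ and horizontal component at least $9^j\theta$ in modulus. The second has norm at most $C9^{-j}$. So for some $j_0=O(l)$, the vector $(g^{j_0}c)'(s_*)$ has slope at most $1/2$ and horizontal component at least $1$ in modulus.

By (W1), the curve $g^{j_0}c$ has scale $\Delta$ in coordinates, for some $\Delta$ with $\theta^{-1}\le\Delta\le e^{O(l)}$. On the interval $|s-s_*|\le\Delta^{-3}$, which lies in $[0,1]$, its derivative varies by $O(\Delta^{-1})$. This part of the curve is therefore a 1-Lipschitz graph in $R$, extending horizontally at least $\Delta^{-3}/2$ on each side of the marked point. Its higher derivatives are controlled by (W2).

Now apply graph transforms along the orbit of the marked point. At each step the domain grows by a factor at least $9$ on each side, until it reaches the corresponding end of $[-1,1]$. By (W3), the parameter controlling the derivatives is halved at each step, until it reaches $1$. After $O(l)$ steps we have an admissible arc, and further transforms preserve admissibility.

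The last assertion follows from $|c'(s_*)|\ge\theta/C$ and $|c''|\le K_2$. ∎

## 7. Proof of Proposition 2

The measure $\hat\mu$, the number $\varepsilon_1$ and the admissible arcs have been fixed. Take a small $\varepsilon>0$, and let $n,m,t,t',\mathcal S$ be as in Lemma 6. Below, the constants in $O(\cdot)$ do not depend on $\varepsilon$, on $n$, or on the admissible arc. We take $n$ large in terms of $\varepsilon$.

Put
$$t_0=t-q_0,\qquad t_1=t'+q_0,\qquad\tau=t_1-t_0,\qquad C_1=2\log L+2.$$
Let $l$ be the least integer with $2^{l/2}\ge4e^{C_1m}$. Then $l=O(m)$ and $\log(1/\theta)=O(m)$.

Fix an admissible arc $\gamma$, the graph of $u$, and a point $\hat x\in\mathcal S$. We construct one subarc of $\gamma$ from $\hat x$.

**Step 1: a connecting orbit for every pair of words.** For $w,w'\in\{0,1\}^l$, apply Lemma 6(c) to the fences $\mathcal F(u_w,0)$ and $\mathcal F(0,v_{w'})$. Let $\hat z$ be the resulting point, and put $z=z_{w,w'}=\pi\hat z$. By Lemma 6(b),
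$$\sum_{m\le j<n-m}d(f^jz,\mathcal O)\ge c_0(n-2m)-2m-1,$$
which tends to infinity with $n$ if $\varepsilon$ is small.

If $f^tz$ lay in the part $f^{-q_0}\{x=0\}$ of the first fence, its forward orbit would approach $\mathcal O$ at a uniform exponential rate, and this sum would be bounded. The same argument in backward time excludes $f^{t'}z\in f^{q_0}\{y=0\}$. Hence
$$z_0:=f^{t_0}z\in\{y=u_w(x)\},\qquad z_1:=f^{t_1}z\in\{x=v_{w'}(y)\}.$$

**Step 2: transversality at both ends.** Fix $w$, and parametrize the graph of $u_w$ affinely in $x$. As a curve in $M$ it has scale $4L$. Regard it as sitting at time $t_0$.

By (W1), cutting it into $O(L^m)$ pieces makes all iterates up to time $m$ bounded. From time $m$ to time $n-m$, the orbits of all the points $z_{w,w'}$ stay within $1/n$ of the orbit of $\pi\hat x$. Lemma 7, with $\delta=\varepsilon/2$, handles this interval at the cost of a factor at most $e^m$. A further factor $O(L^m)$ handles the times up to $t_1$.

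So all the points $f^{t_0}z_{w,w'}$, as $w'$ varies, lie on at most $e^{C_1m}$ pieces $c$ of the graph such that $f^jc$ is bounded for $0\le j\le\tau$. Symmetrically, for fixed $w'$, all the points $f^{t_1}z_{w,w'}$ lie on at most $e^{C_1m}$ pieces $c^*$ of the graph of $v_{w'}$ such that $f^{-j}c^*$ is bounded for $0\le j\le\tau$.

Exclude the pair $(w,w')$ if $w'$ is bad for one of the curves $f^\tau c$ attached to $w$, or if $w$ is bad for one of the curves $f^{-\tau}c^*$ attached to $w'$. By Lemma 9, the number of excluded pairs is at most
$$2\cdot2^l\cdot e^{C_1m}\,2^{l/2}\le\tfrac12\,4^l.$$
Fix a remaining pair, its point $z$, and pieces $c$ through $z_0$ and $c^*$ through $z_1$.

**Step 3: expansion along the curve.** Put $D=Df^\tau(z_0)$. By Lemma 6(b) and (c), the Birkhoff sums of $\psi$ and $\omega$ along $\hat z$ satisfy the hypothesis of Lemma 1 with error $O(m)$. Since $t_0=O(m)$ and $t_1=n+O(m)$, we get
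$$\log\|D\|=\lambda n+O(m).$$

Let $e$ be a unit tangent vector to $c$ at $z_0$, and let $e^*$ be the velocity of $f^{-\tau}c^*$ at $z_0$. Boundedness gives $|e^*|\le1$ and $|De^*|\le1$. Transversality at $z_0$ gives $|e\wedge e^*|\ge\theta/C$. Expanding a unit vector in the basis $e,e^*$, we obtain
$$\|D\|\le C\theta^{-1}(|De|+1).$$
Transversality at $z_1$, together with $|c'|\le1$, gives $|De|\ge\theta/C$. Therefore $\theta^2\|D\|/C\le|De|\le\|D\|$, and so
$$\log|De|=\lambda n+O(m).\tag{6}$$

**Step 4: the subarc.** Apply Lemma 10 to $f^\tau c$ at $z_1$, with $k=\lceil C_2l\rceil$, and let $I$ be the resulting interval. Put
$$\gamma_{\hat x}=g^{-(l+l_0)}c(I)\subset\gamma,\qquad T=q(l+l_0)+\tau+qk=n+O(m).$$
The time $T$ depends neither on $\gamma$ nor on $\hat x$. By construction, $f^T\gamma_{\hat x}$ is admissible. This is item 1 of the proposition.

The curves $f^jc$, $0\le j\le\tau$, have speed at most $1$, and $\theta^2\le1/n$. So every $x\in\gamma_{\hat x}$ satisfies
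$$d\big(f^{\,q(l+l_0)-t_0+j}x,\ f^j\pi\hat x\big)\le2/n\qquad(m\le j<n-m).\tag{7}$$
The time shift in (7) is the same for all $\hat x\in\mathcal S$. By Lemma 6(a), points of different subarcs are $(T,\varepsilon_1)$-separated. This is item 2.

By (7) and Lemma 6(b), $\operatorname{dist}(e_T(x),\mu)=O(\varepsilon)$ on $\gamma_{\hat x}$.

The speed of $c$ varies by a bounded factor, because $c$ is a piece of a 1-Lipschitz graph parametrized affinely in $x$. The speed of $f^\tau c$ varies by a bounded factor on $I$, by Lemma 10. So (6) holds, with the same form of error, at every point of $c(I)$. The other $T-\tau=O(m)$ iterates contribute $O(m)$. Hence
$$\Big|\frac1TS_T\psi(T_x\gamma)-\lambda\Big|=O(\varepsilon)\qquad(x\in\gamma_{\hat x}).$$

Finally, the number of subarcs is $N=|\mathcal S|\ge e^{(h-O(\varepsilon))T}$. Since $\varepsilon$ is arbitrary and the implied constants do not depend on it, Proposition 2 follows. This completes the proof of Theorem A and its corollaries. ∎
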